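\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=2.9cm]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{nota}[lem]{Notation}
\newtheorem{para}[lem]{}
\numberwithin{equation}{lem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Rb}{\overline{\R}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sA}{\mathcal{A}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ep}{Ep}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\sr}{sr}
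\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Coker}{Coker}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\begin{psmallmatrix}#1&#2\\#3&#4\end{psmallmatrix}}

\title[Symplectic groups over polynomial rings]{Bounded generation and
quasimorphisms of symplectic groups over polynomial rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $\Sp_{2n}(\Z[x])$ and $\Sp_{2n}(\Q[x])$ are not boundedly
generated by elementary matrices and have infinite commutator width. This
settles the symplectic case of the bounded generation problem for these rings.
For $n\ge4$ we determine all their homogeneous quasimorphisms: they correspond
to the signed measures of total mass zero on the extended real line. We deduce
an exact formula for the stable commutator length, which takes transcendental
values.
\end{abstract}

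\maketitle
\tableofcontents

\section{Introduction}

This paper studies the symplectic groups over $\Z[x]$ and $\Q[x]$ by means of
the real points of the affine line. These points obstruct bounded generation,
and a calculus of symbols shows that they account for every quasimorphism.

\begin{para}
Let $G$ be a simply connected Chevalley group of rank at least two and $R$ a
commutative ring. The elementary subgroup of $G(R)$ is \emph{boundedly
generated by elementary matrices} if each of its elements is a product of a
bounded number of root elements. This holds for rings of algebraic integers, by
Carter--Keller \cite{CK} and Tavgen' \cite{Ta}, and for $\mathbb F_q[x]$, by
Nica \cite{Ni} and Kunyavski\u\i--Plotkin--Vavilov \cite{KPV}. Van der Kallen
\cite{vdK} proved that it fails for $\SL_n(k[x])$ when the field $k$ has
infinite transcendence degree. His argument needs arbitrarily many
algebraically independent constants, and it left the rings $\Z[x]$ and $\Q[x]$
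open. Shalom \cite{Sh} drew attention to the problem for $\Z[x_1,\dots,x_d]$ in
connection with property (T), and \cite{KPV} surveys it for all Chevalley
groups. We know of no earlier answer over these rings, for any $G$.

A related problem is to find the quasimorphisms of these groups. Mimura
\cite{Mi1} showed that all quasimorphisms of $\SL_n(R)$ are bounded if $R$ is
euclidean and $n\ge6$. For $n\ge2$ the groups $\Sp_{2n}(\Z[x_1,\dots,x_d])$ have
property (T) by \cite{EJK}. Their quasi-cocycles with values in unitary
representations without invariant vectors are bounded by \cite{Mi2}. That
result does not cover the trivial representation, that is, quasimorphisms.
\end{para}

\begin{para}
Let $\Lambda$ be a subring of $\Q$. A matrix $g\in\Sp_{2n}(\Lambda[x])$ defines
a path $\R\to\Sp_{2n}(\R)$. Lifting it to the universal covering and applying
the symplectic rotation number gives a continuous function
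\[\mu_g:\Rb=[-\infty,+\infty]\to\R,\]
well defined up to a constant, see Definition \ref{defn:mu} and
\ref{para:measures}. We write $\osc\mu=\sup\mu-\inf\mu$. Let $M_0(\Rb)$ be the
space of finite signed Borel measures on $\Rb$ of total mass zero, with the
total variation norm.
\end{para}

Our results are the following two theorems.

\begin{thm}[see Theorem \ref{thm:BG}]\label{intro:BG}
Let $n\ge2$. Let $R$ be $\Q[x]$, or a finitely generated ring with infinitely
many homomorphisms to $\R$, such as $\Z[x_1,\dots,x_d]$ with $d\ge1$. Then the
elementary subgroup of $\Sp_{2n}(R)$ is not boundedly generated by elementary
matrices, and it has infinite commutator width.
\end{thm}

\begin{thm}[see Theorem \ref{thm:main}, Corollary \ref{cor:scl}]\label{intro:main}
Let $\Lambda\subset\Q$ be a subring, $n\ge4$, and $G=\Sp_{2n}(\Lambda[x])$.
\begin{enumerate}[label=(\arabic*)]
\item The formula $\phi_\nu(g)=\int\mu_g\,d\nu$ identifies $M_0(\Rb)$ with the
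space of homogeneous quasimorphisms of $G$. The defect of $\phi_\nu$ is
$\frac n2\|\nu\|$.
\item The stable commutator length of $g\in G$ is
\[\scl(g)=\frac{\osc\mu_g}{2n}.\]
\end{enumerate}
\end{thm}

In particular $\scl$ takes transcendental values on the finitely generated
linear group $\Sp_8(\Z[x])$. The examples with irrational values in \cite{Zh}
and \cite{HL} are central extensions of groups acting on the circle.

We do not settle the problem for $\SL_n$, $n\ge3$. Our obstruction needs the
real Lie group to have infinite fundamental group, and among split simple groups
this happens only in the symplectic case.

Theorem \ref{intro:BG} follows quickly from the classical properties of the
rotation number \cite{GW}, \cite{BG}. For $\SL_2$ over rings of continuous real
functions the winding obstruction is well known, cf.\ \cite{Va2}, and
integration of rotation numbers is a standard source of quasimorphisms in
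dynamics \cite{BG}, \cite{GG}. The main work is to show that there are no other
quasimorphisms. In section \ref{sec:symbols} we attach to a quasimorphism a
symbol $[Q,b]$, which depends on a symmetric form $Q$ over $\Lambda[x]/(b)$. It
is a coarse version of the symplectic Mennicke symbols of \cite{BMS}. Using the
$K$-theory of automorphisms as in \cite{Gr}, we prove that this symbol is bounded
when $b$ has no real zero. In section \ref{sec:main} we remove the real zeros
at a cost proportional to $\osc\mu_g$. For the link between Sturm sequences and
the Maslov index which underlies this step see \cite{BL}.

\begin{nota}
\begin{enumerate}
\item Rings are commutative with unit, and $\Lambda$ is a subring of $\Q$.
\item For a matrix $P$ we write $P^t$ for its transpose and $P^{-t}=(P^t)^{-1}$.
The matrix units are $E_{ij}$.
\item $E_m(A)\subset\SL_m(A)$ is the subgroup generated by the $1+aE_{ij}$,
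$i\neq j$, and $E(A)=\bigcup_mE_m(A)$.
\end{enumerate}
\end{nota}

\section{Preliminaries on quasimorphisms and symplectic groups}

\begin{para}\label{para:qm}
We recall some facts from \cite[Chapter 2]{Ca}. A \emph{quasimorphism} of a
group $G$ is a map $\psi:G\to\R$ whose \emph{defect}
\[D(\psi)=\sup_{g,h}|\psi(gh)-\psi(g)-\psi(h)|\]
is finite. It is \emph{homogeneous} if $\psi(g^N)=N\psi(g)$ for all $N\in\Z$.
The \emph{homogenization} $\bar\psi(g)=\lim\psi(g^N)/N$ is a homogeneous
quasimorphism with $|\bar\psi-\psi|\le D(\psi)$ and $D(\bar\psi)\le2D(\psi)$.

A homogeneous quasimorphism $\phi$ is invariant under conjugation, additive on
commuting elements, and bounded by $D(\phi)$ on commutators. If $G$ is perfect,
$\scl(g)$ is the limit of $\frac1N$ times the commutator length of $g^N$.
Bavard's duality theorem \cite{Bav} says that
\begin{equation}\label{eq:bavard}
\scl(g)=\sup_{\phi\neq0}\frac{|\phi(g)|}{2D(\phi)},
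\end{equation}
where $\phi$ runs over the homogeneous quasimorphisms.
\end{para}

\begin{para}\label{para:sp}
Let $A$ be a ring and $J=\smat{0}{1}{-1}{0}\in\GL_{2n}(A)$. The group
$\Sp_{2n}(A)$ preserves the form $\omega(v,v')=v^tJv'$. For $n\times n$ matrices
$S=S^t$ and $P\in\GL_n(A)$ it contains
\[U(S)=\mat1S01,\qquad L(S)=\mat10S1,\qquad H(P)=\mat P00{P^{-t}}.\]
The \emph{elementary} symplectic matrices are the $H(1+aE_{ij})$, and the
$U(S)$ and $L(S)$ with $S=aE_{ii}$ or $S=a(E_{ij}+E_{ji})$, where $a\in A$ and
$i\ne j$. They generate $\Ep_{2n}(A)$. Every $U(S)$ or $L(S)$ is a product of at
most $n^2$ of them.

We write $g\perp g'$ for the orthogonal sum, and identify $g$ with $g\perp1$. In
particular $\SL_2(A)=\Sp_2(A)\subset\Sp_{2n}(A)$. This copy of $\SL_2(A)$ must
not be confused with $H(\SL_2(A))$. The unions over all $n$ are denoted by
$\Sp(A)$ and $\Ep(A)$.
\end{para}

\begin{para}\label{para:K}
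We write $\sr(A)\le3$ if for every unimodular row $(a_1,\dots,a_m)$ with
$m\ge4$ there are $t_i\in A$ such that $(a_i+t_ia_m)_{i<m}$ is unimodular. This
condition passes to arbitrary products of rings. We use the following results.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} $\sr(\Lambda[x])\le3$, and
$\SL_m(\Lambda[x])\subset E(\Lambda[x])$ for all $m$, see
\cite[Chapters V and XII]{Ba}.
\item\label{K2} If $\sr(A)\le3$, then $\GL_4(A)\cap E(A)=E_4(A)$, see \cite{Va1}.
\item\label{K3} $\Ep(A)$ is normal in $\Sp(A)$. If $\sr(A)\le3$ and $n\ge4$,
then $\Sp_{2n}(A)\cap\Ep(A)=\Ep_{2n}(A)$, see \cite{St}.
\item\label{K4} $\Sp_{2n}(A)=\Ep_{2n}(A)$ for $A=\Lambda[x_1,\dots,x_d]$ and
$n\ge2$, see \cite{GMV}. For $n\ge3$ this group is perfect, by the commutator
relations.
\end{enumerate}
\end{para}

\begin{lem}\label{lem:elem}
For $n\ge2$, a homogeneous quasimorphism $\phi$ of $\Sp_{2n}(A)$ vanishes on all
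elementary matrices.
\end{lem}
\begin{proof}
The matrices $H(1+aE_{ij})$ and $U(a(E_{ij}+E_{ji}))$ are conjugate to their
inverses under $H(1-2E_{ii})$, so $\phi$ vanishes on them. The function
$S\mapsto\phi(U(S))$ is additive and invariant under $S\mapsto PSP^t$. For
$P=1+E_{ij}$ we have
\[P(aE_{jj})P^t=aE_{jj}+a(E_{ij}+E_{ji})+aE_{ii},\]
whence $\phi(U(aE_{ii}))=0$. Finally $L(S)$ is conjugate to $U(-S)$ under $J$.
\end{proof}

The next lemma is the usual surjective stability, with the number of factors
counted.

\begin{lem}\label{lem:red}
Let $\sr(A)\le3$. Every $g\in\Sp_{2n}(A)$ can be written as $g=\varepsilon h$,
where $h\in\SL_2(A)$ and $\varepsilon$ is a product of at most $4n^2$ elementary
matrices.
\end{lem}
\begin{proof}
Let $n\ge2$, let $e,f$ be the last hyperbolic pair of the standard basis, with
$\omega(e,f)=1$, and let $W$ be its orthogonal complement. For $w\in W$ and
$c\in A$ set
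\[T_e(w,c)v=v+\omega(e,v)w+\omega(w,v)e+c\,\omega(e,v)e,\]
and define $T_f(w,c)$ likewise. Each of these maps is a product of at most
$2n-1$ elementary matrices. The stabilizer of $f$ is the semidirect product of
the group of all $T_f(w,c)$ with $\Sp_{2n-2}(A)$.

Write the unimodular vector $gf$ as $u+\xi e+\eta f$ with $u\in W$. The map
$T_e(w,c)$ sends $(u,\xi,\eta)$ to
\[\bigl(u+\eta w,\ \xi+c\eta+\omega(w,u+\eta w),\ \eta\bigr).\]
As $2n\ge4$ and $\sr(A)\le3$, we can thus make $(u,\xi)$ unimodular. The map
$T_f(w,c)$ replaces $\eta$ by $\eta+\omega(w,u)-c\xi$, so next we can make
$\eta=1$. A third map $T_e(-u,c)$ then takes our vector to $f$, and a fourth
map $T_f(w,c)$ takes the resulting matrix into $\Sp_{2n-2}(A)$. We have used at
most $4(2n-1)=4n^2-4(n-1)^2$ factors, and we conclude by induction.
\end{proof}

\section{Recollections on the rotation number}

The results of this section are classical, see \cite{GW} and \cite{BG}. We give
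proofs because we need the exact constants.

\begin{para}\label{para:alpha}
Identify $\R^{2n}$ with $\CC^n$ by $(u,v)\mapsto u+iv$. Write $g\in\Sp_{2n}(\R)$
as $g=p_g+q_g$, with $p_g$ complex linear and $q_g$ antilinear. The identity
$\omega(gv,g(iv))=\omega(v,iv)$ reads
\[|p_gv|^2-|q_gv|^2=|v|^2.\]
Hence $p_g$ is invertible and $\|q_gp_g^{-1}\|<1$. Applying this to $g^t$ gives
$\|p_g^{-1}q_g\|<1$. Therefore
\[p_{gh}=p_g(1+Z)p_h,\qquad Z=(p_g^{-1}q_g)(q_hp_h^{-1}),\]
where $Z$ is complex linear with eigenvalues $z_1,\dots,z_n$ in the open unit
disc.

Let $\widetilde\Sp_{2n}$ be the universal covering group of $\Sp_{2n}(\R)$. Let
$\alpha:\widetilde\Sp_{2n}\to\R$ be the continuous function with $\alpha(1)=0$
and $\det_\CC p_g\in\R_{>0}\,e^{2\pi i\alpha(g)}$. By continuity and
connectedness
\begin{equation}\label{eq:cocycle}
\alpha(gh)-\alpha(g)-\alpha(h)=\frac1{2\pi}\sum_{j=1}^n\operatorname{Arg}(1+z_j),
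\qquad |\operatorname{Arg}(1+z_j)|<\frac\pi2 .
\end{equation}
So $D(\alpha)\le n/4$. The \emph{rotation number} $\rho$ is the homogenization
of $\alpha$. It satisfies
\begin{equation}\label{eq:rho}
D(\rho)\le\frac n2,\qquad
\Bigl|\rho(g)-\frac{\alpha(g^N)}N\Bigr|\le\frac n{4N}\quad(N\ge1).
\end{equation}
In particular $\rho$ is continuous. Both $\alpha$ and $\rho$ are additive for
orthogonal sums.
\end{para}

\begin{defn}\label{defn:mu}
Let $T\subset\R$ be an interval and $g:T\to\Sp_{2n}(\R)$ a continuous map. Choose
a continuous lift $\tilde g$ to $\widetilde\Sp_{2n}$ and set
$\mu_g=\rho\circ\tilde g$. Two lifts differ by a central element, so $\mu_g$ is
well defined up to a constant.
\end{defn}

\begin{lem}\label{lem:mu}
Up to additive constants the following hold.
\begin{enumerate}[label=(\arabic*)]
\item\label{mu1} $\mu_{g^N}=N\mu_g$, $\mu_{g\perp h}=\mu_g+\mu_h$, and
$\osc(\mu_{gh}-\mu_g-\mu_h)\le n$.
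\item\label{mu2} If $g$ is an elementary matrix over the ring $C(T,\R)$, then
$\mu_g=0$.
\item\label{mu3} For the path
\[w(t)=\mat1{-t}01\mat10t1=\mat{1-t^2}{-t}t1\]
we have $\mu_w=\sigma$, where $\sigma(t)=\frac1\pi\arcsin\frac t2$ for
$|t|\le2$ and $\sigma(t)=\frac12\sgn t$ for $|t|\ge2$.
\item\label{mu4} Let $h:T\to\SL_2(\R)$ have first row $(a,b)$, and let
$\vartheta$ be a continuous function with $a+ib\in\R_{>0}\,e^{\pi i\vartheta}$.
Then $\osc\vartheta\le2\osc\mu_h+2$.
\end{enumerate}
\end{lem}
\begin{proof}
\ref{mu1} follows from \ref{para:alpha}.

\ref{mu2}. Let $\tilde e(t)$ be the lift of a one-parameter group of elementary
matrices. It is conjugate to $\tilde e(2t)=\tilde e(t)^2$ under the lift of a
diagonal matrix. Hence $\rho(\tilde e(t))=0$.

\ref{mu3}. Let $n=1$. By \eqref{eq:cocycle}, $\alpha$ is a homomorphism on the
preimage of the group of rotations, and also on the preimage of the diagonal
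group. So $\rho=\alpha$ on both. By conjugation invariance and continuity,
\[2\cos2\pi\rho(h)=\max\bigl(-2,\min(2,\operatorname{tr}h)\bigr)
\quad\text{for all }h.\]
Lift $w$ with $\tilde w(0)=1$. As $\operatorname{tr}w(t)=2-t^2$, we get
$\mu_w=\pm\sigma$ on each of the two half-lines. Since
$p_{w(t)}=1-\frac{t^2}2+it$, the number $\alpha(\tilde w(t))$ has the sign of
$t$. The inequality $|\rho-\alpha|\le\frac14$ at $t=\pm2$ shows that both signs
are $+$.

\ref{mu4}. We have $a+ib=h^t(1)=\bar p_h+q_{h^t}(1)$ and $|q_{h^t}(1)|<|p_h|$.
Thus $\osc(\vartheta+2\alpha\circ\tilde h)\le1$. Now use
$|\rho-\alpha|\le\frac14$.
\end{proof}

\section{Failure of bounded generation}

\begin{thm}\label{thm:BG}
Let $R$ be a ring with a homomorphism $R\to C([0,1],\R)$ whose image contains a
nonconstant function, and let $n\ge1$.
\begin{enumerate}[label=(\arabic*)]
\item There is a product $g$ of two elementary matrices such that, for all
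$N\ge1$, the power $g^N$ is neither a product of fewer than $N/n$ conjugates of
elementary matrices, nor of fewer than $N/2n$ commutators, in $\Sp_{2n}(R)$.
\item The space of homogeneous quasimorphisms of $\Ep_{2n}(R)$ has infinite
dimension.
\end{enumerate}
\end{thm}

This contains Theorem \ref{intro:BG}. Indeed, for a finitely generated ring the
homomorphisms to $\R$ form a real algebraic set, and an infinite real algebraic
set contains an arc.

\begin{proof}
Let $f\in R$ have nonconstant image. Choose $s_0,s_1,\ldots\in[0,1]$ with
$f(s_0)<f(s_1)<\cdots$. For $j\ge1$ put
\[\phi_j(g)=\mu_g(s_j)-\mu_g(s_0).\]
By Lemma \ref{lem:mu} this is a homogeneous quasimorphism of $\Sp_{2n}(R)$ of
defect at most $n$, and it vanishes on the elementary matrices.

For $k\ge1$ choose integers $M>0$ and $M'$ such that $P_k=Mf-M'$ satisfies
$P_k(s_{k-1})\le-2$ and $P_k(s_k)\ge2$. By Lemma \ref{lem:mu}\ref{mu3} the
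number $\phi_j(w(P_k))$ is $1$ for $j\ge k$ and $0$ for $j<k$. So the $\phi_j$
are linearly independent on $\Ep_{2n}(R)$, which proves (2).

Let $g=w(P_1)$, so that $\phi_1(g^N)=N$. On a product of $r$ conjugates of
elementary matrices we have $|\phi_1|\le rn$, and on a product of $r$
commutators $|\phi_1|\le2rn$. This proves (1).
\end{proof}

\section{Some auxiliary results from \texorpdfstring{$K$}{K}-theory}

From now on $R=\Lambda[x]$. As in \cite{vdK}, we obtain uniform bounds by
working over an infinite product $\sR$ of copies of $R$. A family of matrices of
a fixed size over $R$ lies in the elementary group over $\sR$ if and only if its
members are products of a bounded number of elementary matrices.

The next proposition contrasts with Theorem \ref{thm:BG}: powers which are long
in the symplectic group become short in the linear group. The first half of its
proof follows Grayson's description \cite{Gr} of the Grothendieck group of
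automorphisms.

\begin{prop}\label{prop:powers}
For $h\in\SL_2(R)$ there is an $r$ such that every $h^{2N}$, $N\ge1$, is a
product of at most $r$ matrices $1+aE_{ij}$, $i\ne j$, in $\SL_4(R)$.
\end{prop}
\begin{proof}
Let $S=R[X,X^{-1}]$, and let $\Sigma\subset R[X]$ be the set of monic polynomials
whose constant term is a unit. Let $\sA$ be the exact category of $S$-modules
which are finitely generated and projective over $R$. We write its objects as
pairs $(M,\theta)$, where $\theta$ is the action of $X$.

Let $F\in M_m(S)$ be invertible over $\Sigma^{-1}S$. Then $FF'=F'F=s$ for some
$F'\in M_m(S)$ and $s\in\Sigma$. So $\Coker F$ is finite over $R$, and
$F\otimes_Rk$ is injective for every residue field $k$ of $R$. It follows that
$\operatorname{Tor}_1^R(\Coker F,k)=0$ for all $k$, whence $\Coker F\in\sA$. The
class of $\Coker F$ is additive for products of such matrices. Thus we get a
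homomorphism
\[\partial:K_1(\Sigma^{-1}S)\to K_0(\sA),\qquad
s^{-1}F\mapsto[\Coker F]-m[S/sS].\]

Let $B\subset\Sigma^{-1}S$ be the ring of fractions $f/s$ with $f\in R[X]$,
$s\in\Sigma$, and $\deg_Xf\le\deg_Xs$. Evaluation at $X=0$ and $X=\infty$ gives a
homomorphism $B\to R\times R$. It is surjective, since $(a+a'X)/(1+X)$ maps to
$(a,a')$. If $f/s$ maps to $(1,1)$, then $f\in\Sigma$ and $\deg_Xf=\deg_Xs$, so
$f/s$ is a unit of $B$. Hence the kernel lies in the Jacobson radical.

Put $\chi=\det(X-h)\in\Sigma$. Since $\det h=1$, we have
$(X-h)(X-h^{-1})=\chi$. Therefore
\[\Theta=(X-h)(X-h^{-1})^{-1}=\chi^{-1}(X-h)^2\]
lies in $\SL_2(B)$. Its image over $R\times R$ is $(h^2,1)$, which lifts to
$E(B)$ by \ref{K1}. A matrix of determinant one which is congruent to $1$ modulo
the Jacobson radical lies in $E(B)$. So $\Theta\in E(B)$, and
$\partial\Theta=0$ gives
\[[R^2,h]=[R^2,h^{-1}]\quad\text{in }K_0(\sA).\]

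Now let $\sR=\prod_{N\ge1}R$. For $(M,\theta)\in\sA$ the sequence
$(\theta^N)_N$ is an automorphism of the finitely generated projective
$\sR$-module $M\otimes_R\sR=\prod_NM$. Its class in $K_1(\sR)$ is additive in
short exact sequences. Hence $(h^N)_N$ and $(h^{-N})_N$ have the same class,
that is, $(h^{2N})_N\in E(\sR)$. As $\sr(\sR)\le3$, this matrix lies in
$E_4(\sR)$ by \ref{K2}.
\end{proof}

\begin{cor}\label{cor:levi}
Let $\phi$ be a homogeneous quasimorphism of $\Sp_{2n}(R)$ with $n\ge4$. Then
$\phi(H(h))=0$ for all $h\in\SL_2(R)$.
\end{cor}
\begin{proof}
Proposition \ref{prop:powers} and Lemma \ref{lem:elem} give
$2N|\phi(H(h))|\le rD(\phi)$ for all $N$.
\end{proof}

\begin{lem}\label{lem:ext}
Let $4\le n\le n'$. Every homogeneous quasimorphism $\phi$ of $G=\Sp_{2n}(R)$
extends to one of $G'=\Sp_{2n'}(R)$.
\end{lem}
\begin{proof}
For each $g\in G'$ fix a decomposition $g=\varepsilon_gh_g$ as in Lemma
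\ref{lem:red}, taken inside $G$ if $g\in G$. Put $\psi(g)=\phi(h_g)$. By Lemma
\ref{lem:elem}, $\psi-\phi$ is bounded on $G$.

Let $\sR$ be the product of copies of $R$ indexed by the pairs
$(g,g')\in G'\times G'$. The families $(\varepsilon_g)$, $(\varepsilon_{g'})$ and
$(\varepsilon_{gg'})$ lie in the normal subgroup $\Ep(\sR)$ of $\Sp(\sR)$. Hence
so does the family $(h_{gg'}^{-1}h_gh_{g'})\in\SL_2(\sR)$. By \ref{K3} it lies
in $\Ep_{2n}(\sR)$, so $\phi(h_{gg'}^{-1}h_gh_{g'})$ is bounded. Thus $\psi$ is
a quasimorphism, and its homogenization extends $\phi$.
\end{proof}

\section{The symbols of a quasimorphism}\label{sec:symbols}

In this section we fix $n\ge16$ and a homogeneous quasimorphism $\phi$ of
$\Sp_{2n}(R)$. We write $u\approx v$ if $|u-v|$ is bounded by a constant which
depends only on $n$ and $\phi$. By Lemma \ref{lem:elem} we have
$\phi(L(S))\approx0$ for all symmetric $S$.

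\begin{defn}\label{defn:symbol}
Let $b\in R$ be nonzero, let $m\le n$, and let $Q\in M_m(R)$ be symmetric and
invertible modulo $b$. Choose a symmetric $Q'$ with $Q'Q\equiv1$ modulo $b$.
Then
\begin{equation}\label{eq:completion}
g=\mat Qb{(Q'Q-1)/b}{Q'}
\end{equation}
lies in $\Sp_{2m}(R)$, and we define the \emph{symbol} $[Q,b]=\phi(g)$. Any
symplectic matrix $g'$ with the same upper half $(Q,b)$ is of the form $L(S)g$.
Hence $\phi(g')\approx[Q,b]$.
\end{defn}

\begin{prop}\label{prop:symbol}
Whenever the symbols are defined, they have the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $[Q_1\oplus Q_2,b]\approx[Q_1,b]+[Q_2,b]$.
\item\label{S2} $[Q+bS,b]\approx[Q,b]$ for symmetric $S\in M_m(R)$.
\item\label{S3} $[PQP^t,b]\approx[Q,b]$ for $P\in\GL_m(R)$.
\item\label{S4} $[a,b]+[-a,b]\approx0$ for $a\in R$ invertible modulo $b$.
\end{enumerate}
\end{prop}
\begin{proof}
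Let $g$ be as in \eqref{eq:completion}. For \ref{S1} note that
$\phi(g_1\perp g_2)=\phi(g_1)+\phi(g_2)$, because $g_1\perp1$ commutes with
$1\perp g_2$, which is conjugate to $g_2\perp1$. For \ref{S2} use $gL(S)$.

\ref{S3}. The matrix $H(P)gH(P^t)$ has upper half $(PQP^t,b)$. Moreover
$H(P^t)=JH(P)^{-1}J^{-1}$, so that $\phi(H(P))+\phi(H(P^t))=0$.

\ref{S4}. Choose $h=\smat abcd\in\SL_2(R)$ and put $K=\smat0110$. For $Q=aK$
and $Q'=dK$ the matrix $g$ has the rows
\[r_1=(0,a,b,0),\quad r_2=(a,0,0,b),\quad r_3=(c,0,0,d),\quad r_4=(0,c,d,0).\]
Replace its columns $(c_1,c_2,c_3,c_4)$ by $(c_2,c_3,c_4,-c_1)$, and its rows by
$(r_1,r_4,r_3,-r_2)$. These operations are multiplications by two fixed elements
of $\Sp_4(\Z)$, and the result is $H(h)$. So $[aK,b]\approx0$ by Corollary
\ref{cor:levi}.

The form $\operatorname{diag}(1,1,-1)$ on $\Z^3$ has the matrix $1\oplus K$ in
the basis $(1,1,1)$, $(1,0,1)$, $(0,-1,-1)$. By \ref{S1} and \ref{S3},
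\[2[a,b]+[-a,b]\approx[a,b]+[aK,b]\approx[a,b].\qedhere\]
\end{proof}

\begin{cor}\label{cor:nonreal}
Let $h\in\SL_2(R)$ have first row $(a,b)$. If $a$ or $b$ has no real zero, then
$\phi(h)\approx0$.
\end{cor}
\begin{proof}
Replacing $h$ by $hJ$ if necessary, we may assume that $b$ has no real zero. We
have to show that $[a,b]\approx0$. Put $A=R/(b)$.

We claim that $-1$ is a sum of eight squares in $A$. The residue fields of the
artinian ring $\Q[x]/(b)$ are totally imaginary number fields. In such a field
$-1$ is a sum of four squares, by the Hasse--Minkowski theorem. Each local factor
of $\Q[x]/(b)$ contains a copy of its residue field, so $-1$ is a sum of four
squares in $\Q[x]/(b)$. Clearing denominators, we find an integer $N\ge1$ such
that $-N^2$ is a sum of four squares in $A$. The integer $N^2-1$ is also a sum of
four squares, and the claim follows.

Write $-1=y_1^2+\dots+y_8^2$ in $A$. The eight-square identity provides an
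$8\times8$ matrix $P$ with entries $\pm y_i$ such that $PP^t=-1$. Then
$P^{-1}=-P^t$, and $T=P\oplus P^{-1}$ satisfies $TT^t=-1$. By Whitehead's lemma
$T\in E_{16}(A)$, so $T$ lifts to $E_{16}(R)$. Applying \ref{S1}--\ref{S3} to the
scalar matrix $a$ of size $16$, we get
\[16[a,b]\approx16[-a,b].\]
Together with \ref{S4} this gives $[a,b]\approx0$.
\end{proof}

\section{Characterization of the quasimorphisms via measures}\label{sec:main}

\begin{para}\label{para:measures}
Let $g\in\Sp_{2n}(R)$. The function $t\mapsto\det_\CC p_{g(t)}$ is a complex
polynomial without real zeros, so $\alpha(\tilde g(t))$ has finite limits at
$\pm\infty$. The same holds for all powers of $g$. By \eqref{eq:rho} the function
$\mu_g$ therefore extends continuously to $\Rb$. For $\nu\in M_0(\Rb)$ put
\[\phi_\nu(g)=\int_{\Rb}\mu_g\,d\nu.\]
As $\nu$ has mass zero, every continuous function $\mu$ on $\Rb$ satisfies
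\begin{equation}\label{eq:osc}
\Bigl|\int\mu\,d\nu\Bigr|\le\tfrac12\|\nu\|\osc\mu.
\end{equation}
By Lemma \ref{lem:mu}\ref{mu1}, $\phi_\nu$ is a homogeneous quasimorphism with
$D(\phi_\nu)\le\frac n2\|\nu\|$.
\end{para}

\begin{thm}\label{thm:main}
Let $n\ge4$. The map $\nu\mapsto\phi_\nu$ is an isomorphism from $M_0(\Rb)$ onto
the space of homogeneous quasimorphisms of $\Sp_{2n}(R)$, and
$D(\phi_\nu)=\frac n2\|\nu\|$.
\end{thm}

\begin{para}\label{para:s}
For the proof we need to remove real zeros. Let $(a,b)$ be a unimodular row over
$R$, and let $\vartheta:\R\to\R$ be a continuous function with
$a+ib\in\R_{>0}\,e^{\pi i\vartheta}$. The real zeros of $b$ are the points where
$\vartheta\in\Z$, and those of $a$ are the points where
$\vartheta\in\frac12+\Z$. The set
\[V=\vartheta(\R)\cap\tfrac12\Z\]
consists of consecutive elements of $\frac12\Z$. Its cardinality $s(a,b)$ does
not depend on the choice of $\vartheta$, and $s(a,b)\le2\osc\vartheta+1$. If
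$s(a,b)\le1$, then $a$ or $b$ has no real zero.
\end{para}

\begin{lem}\label{lem:sturm}
If $s(a,b)\ge2$, there is a $t\in\Z[x]$ such that $s(a,b+ta)<s(a,b)$ or
$s(a+tb,b)<s(a,b)$.
\end{lem}
\begin{proof}
Both $a$ and $b$ are nonzero. Passing from $(a,b)$ to $(-b,a)$ adds $\frac12$ to
$\vartheta$, so we may assume that $j=\max V$ is an integer. For $k\in\Z$ put
\[U_k=\{\xi\in\R\mid|\vartheta(\xi)-k|<\tfrac12\}.\]
This is a union of components of $\{a\neq0\}$. On it $a$ has the sign $(-1)^k$,
and $b/a=\tan\pi(\vartheta-k)$. The homotopy $(a,b+\lambda ta)$,
$0\le\lambda\le1$, shows that replacing $b$ by $b+ta$ changes neither the sets
$U_k$ nor the values of $\vartheta$ at the zeros of $a$.

Let $j'=\lfloor\min V\rfloor<j$. Then $U_k$ is empty unless $j'\le k\le j$. So
the only element which can be added to $V$ is $j'$, in the case $j'\notin V$. In
that case $b/a>0$ on $U_{j'}$. Thus it suffices to find $t\in\Z[x]$ with
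\begin{equation}\label{eq:t}
b/a+t<0\ \text{ on }U_j,\qquad t>0\ \text{ on }U_{j'}.
\end{equation}

First choose $t_0\in\Z[x]$ which is negative on $U_j$ and positive on $U_{j'}$.
If $j'=j-1$, a suitable integer multiple of $a$ will do. Otherwise the closures
of $U_j$ and $U_{j'}$ are disjoint finite unions of intervals. We then take for
$t_0$, up to sign, a product of linear factors with rational zeros in the
appropriate gaps.

The value $j+\frac12$ is not attained, so $\vartheta=j-\frac12$ at the boundary
points of $U_j$. Hence $b/a$ tends to $-\infty$ at these points, and
\[Y=\{\xi\in U_j\mid b(\xi)/a(\xi)\ge0\}\]
is closed in $\R$. The rational function $b/(at_0)$ has no pole on $Y$, so its
absolute value on $Y$ is less than $(2+x^2)^M$ for some $M$. Then
$t=(2+x^2)^Mt_0$ satisfies \eqref{eq:t}.
\end{proof}

\begin{prop}\label{prop:key}
Let $\phi$ be a homogeneous quasimorphism of $\Sp_{2n}(R)$ with $n\ge4$. There
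is a constant $C$ such that $|\phi(g)|\le C\osc\mu_g$ for all $g$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:ext} we may assume $n\ge16$. Write $g=\varepsilon h$ as in
Lemma \ref{lem:red}. Lemmas \ref{lem:elem} and \ref{lem:mu} give
\[\phi(g)\approx\phi(h),\qquad\osc\mu_h\le\osc\mu_g+4n^3.\]
Let $(a,b)$ be the first row of $h$. By \ref{para:s} and Lemma
\ref{lem:mu}\ref{mu4} we have $s(a,b)\le4\osc\mu_h+5$. By Lemma \ref{lem:sturm},
right multiplication by at most $s(a,b)$ elementary matrices turns $h$ into a
matrix to which Corollary \ref{cor:nonreal} applies. Each multiplication changes
the value of $\phi$ by at most $D(\phi)$. Hence
\[|\phi(g)|\le4D(\phi)\osc\mu_g+C',\]
with $C'$ independent of $g$. Apply this to $g^N$, divide by $N$, and let $N$
tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first compute the defect. Let $P\in\Z[x]$ be nonzero and $N\ge1$. Let $u$ be
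the orthogonal sum of $n$ copies of $\smat1{-NP}01$, and $v$ that of $n$ copies
of $\smat10{NP}1$. By Lemma \ref{lem:mu} we have $\mu_u=\mu_v=0$ and
$\mu_{uv}=n\sigma(NP)$. Letting $N\to\infty$, we get
\[D(\phi_\nu)\ge\frac n2\Bigl|\int\sgn P\,d\nu\Bigr|,\]
where $\sgn P$ is extended to $\pm\infty$ by its limits.

The norm $\|\nu\|$ is the supremum of $\int\delta\,d\nu$ over the step functions
$\delta:\Rb\to\{\pm1\}$ whose finitely many jumps are at real points which are
not atoms of $\nu$. Approximate the jumps by rational numbers. Then $\delta$ is,
away from its jumps, a pointwise limit of functions $\sgn P$. By dominated
convergence $D(\phi_\nu)\ge\frac n2\|\nu\|$. So equality holds, and
$\nu\mapsto\phi_\nu$ is injective.

Now let $\phi$ be any homogeneous quasimorphism. Let
$g_1,\dots,g_r\in\Sp_{2n}(R)$ and $m_1,\dots,m_r\in\Z$. Apply Proposition
\ref{prop:key} to $g_1^{Nm_1}\cdots g_r^{Nm_r}$, divide by $N$, and pass to the
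limit using Lemma \ref{lem:mu}\ref{mu1}. This yields
\[\Bigl|\sum_im_i\phi(g_i)\Bigr|\le C\osc\Bigl(\sum_im_i\mu_{g_i}\Bigr).\]
By homogeneity and continuity the inequality holds for all real $m_i$. So
$\mu_g\mapsto\phi(g)$ defines a bounded linear form on a subspace of
$C(\Rb,\R)/\R$, normed by $\osc$. By the theorems of Hahn--Banach and Riesz it
is given by a measure $\nu\in M_0(\Rb)$. Thus $\phi=\phi_\nu$.
\end{proof}

\begin{cor}\label{cor:scl}
Let $n\ge4$. For all $g\in\Sp_{2n}(R)$ we have $\scl(g)=\frac1{2n}\osc\mu_g$. In
particular
\[\scl\bigl(w(x^2+x)\bigr)=\frac1{4n}+\frac{\arcsin(1/8)}{2\pi n},\]
and this number is transcendental.
\end{cor}
\begin{proof}
The group is perfect by \ref{K4}. By \eqref{eq:bavard} and Theorem
\ref{thm:main},
\[\scl(g)=\sup_{\nu\ne0}\frac{|\int\mu_g\,d\nu|}{n\|\nu\|}.\]
By \eqref{eq:osc} this is at most $\frac1{2n}\osc\mu_g$. If $\mu_g$ is not
constant, the bound is attained by the difference of the Dirac measures at a
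maximum and a minimum of $\mu_g$.

The polynomial $x^2+x$ maps $\R$ onto $[-\frac14,\infty)$, so the second formula
follows from Lemma \ref{lem:mu}\ref{mu3}. Let $\theta=\arcsin\frac18$. The
number $e^{i\theta}$ is algebraic. It is not a root of unity, because
$2\cos2\theta=\frac{31}{16}$ is not an algebraic integer. By the theorem of
Gelfond--Schneider, $\theta/\pi$ is transcendental.
\end{proof}

\end{document}
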